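# Exponentially concentrating multi-bubbles in 3d: construction and rigidity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider solutions of the energy critical wave equation in 3 dimensions that emit no radiation and concentrate ground states at $N\ge2$ fixed points as $t\to\infty$. We prove that they exist for every choice of the points. The scales decay exponentially. Their rate, ratios and signs are read off from a bound state of the Laplacian with $N$ point interactions. Conversely, every such solution with comparable scales obeys this law, unless the signed configuration satisfies an explicit degeneracy condition. That condition never holds for equal signs or for $N\le3$.

## 1 Introduction

The focusing energy critical wave equation
$$\Box\phi:=(-\partial_t^2+\Delta)\phi=-\phi^5,\qquad (t,x)\in\mathbb R\times\mathbb R^3,\tag{1.1}$$
has a family of ground states, or bubbles,
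$$W_q(x)=q\Big(q^4+\frac{|x|^2}{3}\Big)^{-1/2},\qquad q\in\mathbb R\setminus\{0\}.$$
The bubble $W_q$ has the sign of $q$, the scale $\lambda=q^2$ and the tail $\sqrt3\,q/|x|$.

Jendrej and Martel [JM20] discovered that in dimension 5, bubbles placed at arbitrary distinct points can drive one another to concentrate in infinite time, with no radiation. Whether this happens in dimension 3, where the tails are longest, has to our knowledge remained open. We show that it does, and we determine the law of concentration.

**Theorem 1.1** (Rough form of Theorem 1.4). *For any $N\ge2$ distinct points, (1.1) has a solution that converges in the energy space, as $t\to\infty$, to a sum of $N$ positive bubbles concentrating at these points with scales*
$$\lambda_j(t)=(1+o(1))\,c_j^2e^{-2\sigma t}.$$
*The points determine $\sigma>0$ and the ratios $c_j/c_k$. Up to a time translation, the same law holds for every solution that converges to $N$ positive bubbles concentrating at these points with comparable scales.*

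The simplest case is explicit.

**Corollary 1.2** (See Corollary 1.5). *Two bubbles that concentrate at distance $d$, with comparable scales and no radiation, have equal signs and $\lambda_1,\lambda_2=(C+o(1))e^{-2\Omega t/d}$. Here $C>0$, and $\Omega=0.567\ldots$ solves $\Omega e^\Omega=1$. Such solutions exist.*

**Overview of the introduction.** Section 1.1 reviews the literature, Section 1.2 contains the precise statements, and Section 1.3 explains the proof.

### 1.1 Previous works and motivation

**Bubbles at fixed points.** Soliton resolution, proved for (1.1) in the radial case in [DKM13] and along a sequence of times in [DJKM17], does not say which configurations of solitons occur. For bubbles at fixed distinct points, the following is known.

- In dimension 5, [JM20] gives existence at arbitrary points, with $\lambda_j\sim t^{-2}$. Jendrej, Zhang and Zhao [JZZ26] proved rigidity of this rate when the scales are comparable.
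- In dimension 4, Gu, Jendrej and Zhao [GJZ26] obtained existence, with $\log(1/\lambda)\sim t^{2/3}$, when the points form one orbit of a finite orthogonal group.

In these works the scales solve second order ODEs. This description fails in dimension 3, where the generator of scaling decays only like $|x|^{-1}$.

**Dimension 3.** Single bubbles that concentrate in infinite time in the presence of radiation were built in [DK13, Pil21]. Radial solutions have at most one bubble [She]. Kadar constructed multi-solitons with distinct velocities and convergent scales [Kad24b], and solitons that collapse at one point along distinct rays [Kad26]. Chen, Holmer and Shen [CHS26] built concentric two-bubbles from a sign-changing state with faster decay. None of these results concerns ground states at fixed distinct points.

**The resonance.** Our starting point is Kadar's treatment of the scaling mode of a single soliton [Kad24a]. Let $W=W_1$ and $\Lambda=\frac12+x\cdot\nabla$. He cancels an error of size $t^{-p}$ along $\Lambda W$ by adding a multiple of $t^{-p+1}\Lambda W$ and removing its far field without outgoing radiation. The far field returns to the soliton as a multiple of the potential. The scale therefore obeys a *first order* law. He also detects the scale through a conservation law associated with $t\Lambda W$. We use the first device for existence and a version of the second for rigidity.

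### 1.2 Main theorem

Fix distinct $p_1,\dots,p_N\in\mathbb R^3$, with $N\ge2$, and put $d_{jk}=|p_j-p_k|$. Define
$$\Gamma(\sigma)_{jj}=\sigma,\qquad \Gamma(\sigma)_{jk}=-\frac{e^{-\sigma d_{jk}}}{d_{jk}}\quad(j\ne k).$$
By a solution we mean one with $(\phi,\partial_t\phi)\in C_t(\dot H^1\times L^2)$ and $\phi\in L^5_{t,\mathrm{loc}}L^{10}_x$.

**Definition 1.3.** A solution on $[T,\infty)$ is a *pure multi-bubble at $p$* if there are continuous $q_j(t)\ne0$ and $\xi_j(t)$ such that $q_j\to0$, $\xi_j\to p_j$ and
$$\Big\|\phi(t)-\sum_jW_{q_j(t)}(\cdot-\xi_j(t))\Big\|_{\dot H^1}+\|\partial_t\phi(t)\|_{L^2}\to0\qquad\text{as }t\to\infty.$$
Its *signs* are $\iota_j=\operatorname{sgn}q_j$. Its scales are *comparable* if all ratios $q_j/q_k$ are bounded. The pair $(p,\iota)$ is *balanced* if $\Gamma(0)c=0$ for some $c$ with $\iota_jc_j>0$ for all $j$.

**Theorem 1.4.**

*a) (Existence) Let $\sigma>0$, and let $c\in\mathbb R^N$ have no zero entry and satisfy $\Gamma(\sigma)c=0$. There is a pure multi-bubble at $p$ with*
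$$q(t)=ce^{-\sigma t},\qquad |\xi_j(t)-p_j|\lesssim e^{-2\sigma t}.$$
*It satisfies $(\phi,\partial_t\phi)\in C_t(H^2\times H^1)$ and $\|\phi(t)\|_{L^\infty}\sim e^{\sigma t}$.*

*b) (Rigidity) Let $\phi$ be a pure multi-bubble at $p$ with signs $\iota$ and comparable scales. Assume that $(p,\iota)$ is not balanced. Then there are $\sigma>0$ and $c\in\ker\Gamma(\sigma)$, with $\iota_jc_j>0$ for all $j$, such that $e^{\sigma t}q(t)\to c$.*

**Corollary 1.5.** *For unbalanced $(p,\iota)$, a pure multi-bubble with signs $\iota$ and comparable scales exists if and only if some $\Gamma(\sigma)$, $\sigma>0$, has a null vector with these signs. In particular, among solutions with comparable scales:*

1. *Equal signs occur for every $p$. For them $\sigma$ is unique, and $c$ is unique up to a factor.*
2. *For $N\le3$, only equal signs occur.*
3. *Mixed signs occur for $N=4$, at the vertices of any rectangle whose sides satisfy $a^{-1}>b^{-1}+(a^2+b^2)^{-1/2}$.*

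**Remark 1.6** (Point interactions). The equation $\Gamma(\sigma)c=0$ says that $\sum_jc_je^{-\sigma|x-p_j|}/|x-p_j|$ has no constant term in its expansion at any $p_j$. This function is then a bound state of the Laplacian with point interactions of infinite scattering length. Such operators are the classical zero range limits of resonant potentials [AGHH88]. A related spectral condition gives exponential bubbling for the critical heat equation in 3d domains [AdP].

**Remark 1.7** (Hypotheses). Part b) assumes no symmetry, extra regularity or rate of convergence. It does assume comparable scales, as [JZZ26] does. We do not classify solutions at balanced pairs, and we do not claim that $(\sigma,c)$ determines the solution.

### 1.3 Idea of the proof and outline

**The scale law.** A bubble that sends nothing to future null infinity has far field $\sqrt3\,q_j(t+r)/r$, where $r=|x-p_j|$. The expansion of $W$ at infinity has no constant term. Hence the constant term of the total far field must vanish at each $p_j$:
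$$(\mathsf Kq)_j(t):=q_j'(t)+\sum_{k\ne j}\frac{q_k(t+d_{jk})}{d_{jk}}=0.\tag{1.2}$$
Since $\mathsf K(ce^{-\sigma t})=-e^{-\sigma t}\Gamma(\sigma)c$, this explains the theorem.

**Existence.** We build approximate solutions of arbitrary order by alternating between model problems, as in [Hin23, Kad24a]. Correcting them requires an energy estimate with bounded growth per unit time, although a unit of time contains $e^{2\sigma t}$ bubble time scales. We add a virial term to the energy, following [RS11, Jen19, JM20]. We also use a norm in which the gradient degenerates at the bubbles. This makes it unnecessary to modulate the zero modes.

**Rigidity.** Conservation of energy bounds the remainder by $|q|$. At that size, its quadratic effect could be as large as the terms of (1.2). We show that it is smaller on average in time, by a local energy decay estimate modulo the zero modes. We then test the equation against $\eta(t)\partial_qW_q$ and an outgoing spherical wave, and obtain (1.2) with a small error.

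Sections 2 and 3 contain notation and spectral facts. Part a) is proved in Sections 4–6, and part b) in Section 7.

## 2 Set up and notation

We write $P=-\Box$, and $\|\cdot\|$, $\langle\cdot,\cdot\rangle$ for the norm and pairing of $L^2(\mathbb R^3)$. Set
$$V=5W^4,\qquad L=-\Delta-V,\qquad Z_0=\Lambda W,\qquad Z_i=\partial_iW,\qquad \mathcal Z=\operatorname{span}\{Z_0,\dots,Z_3\}.$$
With $\lambda=q^2$ and $\mu=\frac13\|\nabla W\|^2$, we have
$$W_q(\lambda y)=\frac{W(y)}q,\quad (\partial_qW_q)(\lambda y)=-\frac{2\Lambda W(y)}\lambda,\quad \int W_q^5=4\pi\sqrt3\,q,\quad \int\partial_iW_q\,\partial_kW_q=\mu\delta_{ik}.\tag{2.1}$$
Given parameters $q_j(t),\xi_j(t)$, we abbreviate $\lambda_j=q_j^2$, $y_j=(x-\xi_j)/\lambda_j$ and $W_j=W_{q_j}(x-\xi_j)$.

Let $r_0=\frac1{10}\min(1,\min d_{jk})$. The cutoff $\chi_j$ is radial about $p_j$, equals 1 on $B(p_j,r_0)$ and is supported in $B(p_j,2r_0)$. The cutoff $\tilde\chi_j$ equals 1 on $B(p_j,3r_0)$ and is supported in $B(p_j,4r_0)$.

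The advanced solution operator of $P$ is
$$\mathsf GF(t,x)=\frac1{4\pi}\int\frac{F(t+|x-x'|,x')}{|x-x'|}\,dx'.$$
By Huygens' principle, $\mathsf GPu=u$ if $u$ is supported in a fixed bounded set of $x$. We use freely the standard Cauchy theory of (1.1): small data Strichartz bounds, stability and finite speed of propagation [KM08].

## 3 Spectral properties of $W$ and $\Gamma$

### 3.1 Elliptic estimates

**Lemma 3.1** ([DM08], [DKM16, Proposition 3.6]). *The kernel of $L$ in $\dot H^1$ is $\mathcal Z$. The operator $L$ has exactly one negative eigenvalue $-\nu^2$. It is simple, and its normalised eigenfunction $Y$ decays exponentially with its derivatives. Fix $\zeta_a\in C_c^\infty$ with $\langle\zeta_a,Z_b\rangle=\delta_{ab}$ and $\langle\zeta_a,Y\rangle=0$. Then $\|\nabla f\|^2\lesssim\langle Lf,f\rangle$ for all $f\in\dot H^1$ orthogonal to $Y$ and to every $\zeta_a$.*

Write $|f|_s=\sup_y\langle y\rangle^{-s}|f(y)|$.

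**Lemma 3.2.**

*a) There is a linear operator $\mathsf R$ such that, for every $\gamma\in(0,1)$,*
$$L\mathsf Rf=f-\sum_a\langle f,Z_a\rangle\zeta_a,\qquad |\mathsf Rf|_{-1+\gamma}\lesssim_\gamma|f|_{-3+\gamma}.$$

*b) For $H\in C_c^\infty$ we have $\big|H-\sum_a\langle H,\zeta_a\rangle Z_a\big|_{3/2}\lesssim|LH|_{-1/2}$.*

*Proof.* a) The operator $(-\Delta)^{-1}V$ is compact on continuous functions with the norm $|\cdot|_{-1+\gamma}$. Thus $1-(-\Delta)^{-1}V$ has index zero and kernel $\mathcal Z$. Its range is annihilated by the four functionals $\langle\cdot,VZ_a\rangle$, so these define the range. Since $\langle(-\Delta)^{-1}f,VZ_a\rangle=\langle f,Z_a\rangle$, the equation is solvable. The conditions $\langle\mathsf Rf,\zeta_a\rangle=0$ make the solution unique and independent of $\gamma$.

b) Otherwise there are $H_n\in C_c^\infty+\mathcal Z$, orthogonal to all $\zeta_a$, with $|H_n|_{3/2}=1$ and $|LH_n|_{-1/2}\to0$. A subsequence converges in $C^1_{\rm loc}$ to some $H$ with $LH=0$ and $|H|_{3/2}\le1$.

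The spherical harmonics of $H$ of degrees 0 and 1 lie in $\mathcal Z$, by regularity at the origin. A component of degree $l\ge2$ cannot grow like $|y|^l$. It therefore decays like $|y|^{-l-1}$ and vanishes by Lemma 3.1. Orthogonality now gives $H=0$.

It follows that $|\Delta H_n|_{-1/2}$, $H_n(0)$ and $\nabla H_n(0)$ tend to 0. But
$$H_n(y)=H_n(0)+y\cdot\nabla H_n(0)-\frac1{4\pi}\int\Big(\frac1{|y-y'|}-\frac1{|y'|}-\frac{y\cdot y'}{|y'|^3}\Big)\Delta H_n(y')\,dy'.$$
Splitting at $|y'|=2|y|$ bounds the integral by $C|y|^{3/2}|\Delta H_n|_{-1/2}$. This contradicts $|H_n|_{3/2}=1$. ∎

### 3.2 Local energy decay

Let $\mathsf v=\sqrt V\sim\langle y\rangle^{-2}$. Let $\Pi_0$ be the orthogonal projection of $L^2$ onto $\{Z_1,Z_2,Z_3\}^\perp$.

**Lemma 3.3.** *Let $(w,w_\tau)\in C([0,T];H^1\times L^2)$ solve $w_{\tau\tau}+Lw=F$. Uniformly in $T$,*
$$\int_0^T\Big(\|\mathsf v\Pi_0w_\tau\|^2+\inf_{Z\in\mathcal Z}\|\mathsf v(w-Z)\|^2\Big)d\tau\lesssim\sup_\tau\Big(\|w_\tau\|^2+\inf_{Z\in\mathcal Z}\|w-Z\|_{\dot H^1}^2\Big)+\|F\|_{L^1L^2}^2 .$$

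*Proof.* *Step 1: reduction.* The components of $w$ along $Z_1,Z_2,Z_3$ do not contribute. The coefficient $a=\langle w,Y\rangle$ solves $a''-\nu^2a=\langle F,Y\rangle$. Integrating the equation for $a'+\nu a$ from $T$, and that for $a'-\nu a$ from 0, bounds $a$ and $a'$ in $L^2(0,T)$.

Let $P_c$ be the continuous spectral projection, and let $\Pi$ project onto $(\mathsf v\mathcal Z)^\perp$. The quantity $\|\sqrt LP_cw\|^2=\langle Lw,w\rangle+\nu^2a^2$ is bounded by $C\inf_Z\|w-Z\|_{\dot H^1}^2$. By Duhamel's formula, it suffices to show
$$\int_{\mathbb R}\|\mathsf ve^{i\tau\sqrt L}P_cf\|^2+\|\Pi\mathsf ve^{i\tau\sqrt L}L^{-1/2}P_cf\|^2\,d\tau\lesssim\|f\|^2.\tag{3.1}$$

We use the eigenfunction expansion for short range potentials [Agm75]. Let $R_0(k)$ have kernel $e^{ik|y-y'|}/(4\pi|y-y'|)$, and put $M(k)=1-\mathsf vR_0(k)\mathsf v$. This operator is invertible on $L^2$, uniformly for $k\ge k_0>0$. The distorted plane waves diagonalise $LP_c$, and their products with $\mathsf v$ are
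$$e_{k\omega}=M(k)^{-1}(\mathsf ve^{ik\omega\cdot y}).$$
Let $\mathsf E_kh=\int_{S^2}e_{k\omega}h(\omega)\,d\omega$, acting on $L^2(S^2)$. By Plancherel in $\tau$, (3.1) follows from
$$k\|\mathsf E_k\|+\|\Pi\mathsf E_k\|\lesssim1.\tag{3.2}$$
For $k\ge k_0$, this follows from the free trace estimate $\|\mathsf v\int e^{ik\omega\cdot y}h\,d\omega\|\lesssim k^{-1}\|h\|_{L^2(S^2)}$.

*Step 2: small $k$.* We expand as in [JK79]. The operator $M(0)$ is self-adjoint and Fredholm, with kernel $\mathsf v\mathcal Z$. Since $|e^{is}-1-is|\lesssim|s|^{4/3}$, we have in Hilbert–Schmidt norm
$$M(k)=M(0)-\frac{ik}{4\pi}\mathsf v\otimes\mathsf v+O(k^{4/3}).$$
Write the even or odd part of $e_{k\omega}$ as $e^0+e^\perp$, with $e^0\in\mathsf v\mathcal Z$ and $e^\perp\perp\mathsf v\mathcal Z$.

On even functions the kernel is spanned by $\mathsf vZ_0$, and $\int VZ_0=-2\pi\sqrt3\ne0$. Projecting the equation gives
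$$\|e^\perp\|\lesssim1+k\|e^0\|,\qquad k\|e^0\|\lesssim1+k\|e^\perp\|.$$
On odd functions the rank one term vanishes. For $i,l\ge1$, dominated convergence and $VZ_i=-\Delta Z_i$ give
$$\langle M(k)\mathsf vZ_i,\mathsf vZ_l\rangle=\frac{k^2}{8\pi}\iint|y-y'|\,VZ_i(y)\,VZ_l(y')+o(k^2)=-k^2\mu\delta_{il}+o(k^2).$$
Also $\int VZ_ie^{ik\omega\cdot y}=O(k)$. Hence
$$\|e^\perp\|\lesssim1+k^{4/3}\|e^0\|,\qquad k^2\|e^0\|\lesssim k+k^{4/3}\|e^\perp\|.$$
In both cases $k\|e^0\|+\|e^\perp\|\lesssim1$, which proves (3.2). ∎

### 3.3 The interaction matrix

The following facts belong to the theory of point interactions [AGHH88]. We include the short proof.

**Lemma 3.4.**

*a) The zeros of $\det\Gamma$ in $\{\operatorname{Re}z>0\}$ are real. At such a zero $\sigma$, the pole of $\Gamma^{-1}$ is simple, and its residue takes values in $\ker\Gamma(\sigma)$. The dimensions of these kernels add up to the number of negative eigenvalues of $\Gamma(0)$.*

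*b) Exactly one $\sigma>0$ admits a null vector with positive entries, and its kernel is one dimensional.*

*Proof.* Put $f_{z,c}=\sum_jc_je^{-z|x-p_j|}/|x-p_j|$. The resolvent identity for $-\Delta$ gives
$$(z^2-z'^2)\int f_{z,c}f_{z',c'}=4\pi\,c\cdot(\Gamma(z)-\Gamma(z'))c'.$$
If $\Gamma(z)c=0$ with $c\ne0$, the choice $(z',c')=(\bar z,\bar c)$ shows that $z$ is real. Letting $z'\to z=\sigma$ shows that $\Gamma'(\sigma)$ is positive definite. The poles are therefore simple, and $\Gamma\Gamma^{-1}=1$ identifies the range of the residue. The eigenvalues of $\Gamma(\sigma)$ increase strictly to $+\infty$, which gives the count.

By Perron–Frobenius, the lowest eigenvalue is simple and is the only one with a positive eigenvector. It is negative at $\sigma=0$, so it vanishes exactly once. ∎

*Proof of Corollaries 1.2 and 1.5 and Theorem 1.1, given Theorem 1.4.* Equal signs are never balanced, so Lemma 3.4b) gives item 1 and Theorem 1.1. For $N=2,3$, the matrix $\Gamma(0)$ has trace zero and negative determinant. It is thus invertible and has exactly one negative eigenvalue, which gives item 2. For $N=2$ the root solves $\sigma=e^{-\sigma d}/d$.

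For the rectangle, take $c=(1,1,-1,-1)$, with equal signs along the sides of length $a$. With $l=\sqrt{a^2+b^2}$, the condition is $\sigma=e^{-\sigma a}/a-e^{-\sigma b}/b-e^{-\sigma l}/l$. It has a positive root under the stated inequality. ∎

## 4 Approximate solutions

In Sections 4–6 we fix $\sigma,c$ as in Theorem 1.4a), and set
$$\epsilon=e^{-2\sigma t},\qquad \varrho=\epsilon+\min\big(1,\min_j|x-p_j|\big).$$
Functions are defined for $t\ge t_0$, and $t_0$ is increased when necessary. A bound by $\epsilon^{a-}$ means a bound by $C_\gamma\epsilon^{a-\gamma}$ for every $\gamma>0$.

**Definition 4.1.** A smooth function of $t$ lies in $\mathcal O^a$ if it and all its derivatives are $O(\epsilon^{a-})$. A smooth function of $(t,x)$ lies in $\mathcal O^a_k$ if
$$|\partial_t^m\partial_x^\alpha f|\lesssim_{m,\alpha}\epsilon^{a-}\varrho^{-k-|\alpha|}e^{-\sigma|x|/2}\quad\text{for all }m,\alpha.$$
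We call $u$ *admissible* if $u=\sum_j\chi_jW_j+h$, where
$$q-ce^{-\sigma t}\in\mathcal O^{3/2},\qquad |\partial_t^m(\xi_j-p_j)|\lesssim_m\epsilon\quad(m\ge0),\qquad h\in\mathcal O^{1/2}_{-1}.$$

We will use the rules
$$\mathcal O^a_k\,\mathcal O^b_l\subset\mathcal O^{a+b}_{k+l},\qquad \mathcal O^a_k\subset\mathcal O^a_{k+1}\cap\mathcal O^{a-1}_{k-1},\qquad \int\mathcal O^a_k\,dx\subset\mathcal O^{a-\max(k-3,0)}.$$
An admissible $u$ lies in $\mathcal O^{1/2}_1$, and $\chi_j\partial_qW_j\in\mathcal O^0_1$. We write $\mathrm{Err}[u]=Pu-u^5$.

### 4.1 Model operators

**Lemma 4.2.** *Let $a\ge1/2$.*

*a) $\mathsf G$ maps $\mathcal O^a_2$ to $\mathcal O^a_0$. If $u\in\mathcal O^{1/2}_1$ and $F\in\mathcal O^a_2$, then*
$$\mathrm{Err}[u-\mathsf GF]=\mathrm{Err}[u]-F+\mathcal O^{a+2}_4.\tag{4.1}$$

*b) For every $f\in(\mathcal O^a)^N$ there is $\theta\in(\mathcal O^a)^N$ with $\mathsf K\theta=f$ for large $t$.*

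*Proof.* a) Let $r=\varrho-\epsilon$. For small $\gamma$,
$$|\partial_t^mF|\lesssim\epsilon^{a-2\gamma}r^{-2+\gamma}e^{-\sigma|x|/2},\qquad \epsilon(t+d)^{a-2\gamma}\le\epsilon(t)^{a-2\gamma}e^{-3\sigma d/4}.$$
Integration gives $|\partial_t^m\mathsf GF|\lesssim\epsilon^{a-2\gamma}e^{-\sigma|x|/2}$. Spatial derivatives follow inductively from interior estimates for $-\Delta\mathsf GF=F-\partial_t^2\mathsf GF$ on balls of radius $\varrho/2$. For (4.1), note that $u^5-(u-\mathsf GF)^5\in(\mathcal O^{1/2}_1)^4\mathcal O^a_0$.

b) Cut off $f$ so that it vanishes for $t\le t_0$. Then $\hat f(z)=\int e^{zt}f\,dt$ is holomorphic for $\operatorname{Re}z<2\sigma a$ and decays rapidly on vertical lines. By Lemma 3.4, $\Gamma$ is invertible in some strip $2\sigma a-\gamma_0<\operatorname{Re}z<2\sigma a$. There $\Gamma(z)=z+O(1)$. Set
$$\theta(t)=-\frac1{2\pi i}\int e^{-zt}\Gamma(z)^{-1}\hat f(z)\,dz,$$
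integrating along any vertical line in the strip. The result does not depend on the line, so it lies in $\mathcal O^a$. ∎

The next lemma is the multi-bubble form of the first order modulation of [Kad24a].

**Lemma 4.3.** *Consider either of the following cases:*

- *$a=1/2$, $\theta=ce^{-\sigma t}$ and $U_j=W_{\theta_j}(x-p_j)$;*
- *$a\ge3/2$, $\theta\in\mathcal O^a$ and $U_j=W_{q_j+\theta_j}(x-\xi_j)-W_j$, with admissible parameters $q,\xi$.*

*Then*
$$\mathsf G\Big(-\sum_j\chi_j\Delta U_j\Big)=\sum_j\chi_j\big(U_j+\sqrt3(\mathsf K\theta)_j\big)+\mathcal O^a_{-1}.$$

*Proof.* The left side minus $\sum\chi_jU_j$ equals
$$h=-\mathsf G\sum_j\big(\chi_j\partial_t^2U_j-[\Delta,\chi_j]U_j\big).\tag{4.2}$$
The source lies in $\mathcal O^a_1$, so $h\in\mathcal O^a_0$ and $\Delta h\in\mathcal O^a_1$. By interior estimates, it suffices to bound $h-\sqrt3(\mathsf K\theta)_j$ and its $t$ derivatives by $\epsilon^{a-}\varrho$ on $B(p_j,r_0)$.

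Put $F_k=-\chi_k\Delta U_k\in\mathcal O^{a+2}_5$. By (2.1), $\int F_k=4\pi\sqrt3\,\theta_k+\mathcal O^{a+2}$. For $x\in B(p_j,r_0)$, $d=|x-x'|$ and $k\ne j$, Taylor's formula gives
$$\frac{F_j(t+d,x')}d=\frac{F_j(t,x')}d+\partial_tF_j(t,x')+\mathfrak r_j,\qquad \frac{F_k(t+d,x')}d=\frac{F_k(t+d_{jk},x')}{d_{jk}}+\mathfrak r_k.$$
The remainders are bounded by $(\varrho(x)+\varrho(x'))\epsilon^{a+2-}\varrho(x')^{-5}$, so their integrals are $O(\epsilon^{a-}\varrho(x))$. The Newtonian potential of $F_j$ is $U_j+O(\epsilon^{a+2-})$. The other terms add up to $\sqrt3(\mathsf K\theta)_j+\mathcal O^{a+2}$. The argument commutes with $\partial_t$. ∎

### 4.2 Zero modes

The scaling and momentum contents of the error are
$$\Theta^\Lambda_j[u]=\int\chi_j\,\mathrm{Err}[u]\,\partial_qW_j,\qquad \Theta^{mom}_j[u]=\int\chi_j\,\mathrm{Err}[u]\,\nabla u.$$
Integration by parts gives the local momentum identity
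$$\Theta^{mom}_j[u]=\int\chi_j\,\partial_t^2u\,\nabla u+\int(\nabla\chi_j\cdot\nabla u)\nabla u-\int\nabla\chi_j\Big(\frac{|\nabla u|^2}2-\frac{u^6}6\Big).\tag{4.3}$$
Counting orders in (4.3), we obtain for $b\ge0$
$$u\in\mathcal O^{1/2}_1,\quad v\in\mathcal O^{b+1/2}_1\quad\Longrightarrow\quad\Theta^{mom}_j[u+v]-\Theta^{mom}_j[u]\in\mathcal O^{b+1}.\tag{4.4}$$

### 4.3 Iteration

**Proposition 4.4.** *For each $n\ge0$ there is an admissible $u_n$ with $\mathrm{Err}[u_n]\in\mathcal O^{n+5/2}_3$. For $n\ge1$, the centres of $u_n$ and $u_1$ differ by $\mathcal O^2$.*

*Proof.* Take $q=ce^{-\sigma t}$, $\xi=p$ and $u_0=\mathsf G\sum\chi_jW_j^5$. Since $\mathsf Kq=0$, Lemma 4.3 shows that $u_0$ is admissible. Its error $\sum\chi_jW_j^5-u_0^5$ lies in $\mathcal O^{5/2}_3$.

We need one bound without loss:
$$|\partial_t^m\Theta^{mom}_j[u_0]|\lesssim_m\epsilon.\tag{4.5}$$
In this case the source in (4.2) and its $t$ derivatives are $O(\epsilon^{1/2}\varrho^{-1})$, with bounded support. Thus $|\partial_t^mh|+\varrho|\partial_t^m\nabla h|\lesssim\epsilon^{1/2}$. The terms of (4.3) without $h$ vanish by oddness, and the others satisfy (4.5).

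Now let $u=u_n$. Counting orders gives $\Theta^{mom}\in\mathcal O^{n+1}$ and $\Theta^\Lambda\in\mathcal O^{n+3/2}$. We improve these two quantities and then the whole error. In each step, $u$ is the current approximation and $e$ is its error.

*Step 1: translation.* Solve $\mu z_j''=\Theta^{mom}_j[u]$ by integrating twice from infinity. Then $z_j\in\mathcal O^{n+1}$. For $n=0$, (4.5) shows that $z_j$ and its derivatives are $O(\epsilon)$. Composition with
$$\Phi(t,x)=\Big(t,\,x-\sum_j\tilde\chi_j(x)z_j(t)\Big)$$
therefore preserves our classes. The function $\tilde u=u\circ\Phi$ is admissible, with centres $\xi_j+z_j$.

We have $\mathrm{Err}[\tilde u]=e\circ\Phi+F$ with $F\in\mathcal O^{n+3/2}_2$. On $\operatorname{supp}\chi_j$,
$$F=\big(-z_j''\cdot\nabla u-2z_j'\cdot\nabla\partial_tu+(z_j'\cdot\nabla)^2u\big)\circ\Phi.$$
A change of variables gives $\int\chi_j(e\circ\Phi)\nabla\tilde u=\Theta^{mom}_j[u]+\mathcal O^{n+2}$. In $\int\chi_jF\nabla\tilde u$, we may replace $u$ by $W_j$ and integrate the displayed expression over $\mathbb R^3$, at a cost of $\mathcal O^{n+2}$. By parity and the last identity in (2.1),
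$$\int\partial_k\partial_tW_j\,\partial_iW_j=\int\partial_k\partial_lW_j\,\partial_iW_j=0.$$
Only $-\mu z_j''$ remains, so $\Theta^{mom}[\tilde u]\in\mathcal O^{n+2}$.

Replace $u$ by $\tilde u-\mathsf GF$, which is admissible. By (4.1) and (4.4), we now have $e\in\mathcal O^{n+5/2}_3$ and $\Theta^{mom}\in\mathcal O^{n+2}$.

*Step 2: scaling.* Solve $12\pi\mathsf K\theta=\Theta^\Lambda[u]$ with $\theta\in\mathcal O^{n+3/2}$. Put
$$\tilde W_j=W_{q_j+\theta_j}(x-\xi_j),\qquad v=\mathsf G\sum_j\chi_j(\tilde W_j^5-W_j^5).$$
By Lemma 4.3, $v\in\mathcal O^{n+3/2}_1$ and $u+v$ is admissible. The same lemma and $u^3hv\in\mathcal O^{n+7/2}_3$ give
$$\mathrm{Err}[u+v]=e-5\sqrt3\sum_j\chi_jW_j^4(\mathsf K\theta)_j+\mathcal O^{n+7/2}_3.$$
This error still lies in $\mathcal O^{n+5/2}_3$. Since $\int5W_q^4\partial_qW_q=4\pi\sqrt3$,
$$\Theta^\Lambda[u+v]=\Theta^\Lambda[u]-12\pi\mathsf K\theta+\mathcal O^{n+5/2}=\mathcal O^{n+5/2}.$$
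By (4.4), $\Theta^{mom}$ stays in $\mathcal O^{n+2}$. Replace $u$ by $u+v$.

*Step 3: the elliptic problem.* Let $f_j(t,y)=\lambda_j^2(\chi_je)(t,\xi_j+\lambda_jy)$. Then
$$|\partial_t^m\partial_y^\alpha f_j|\lesssim\epsilon^{n+3/2-}\langle y\rangle^{-3-|\alpha|}.$$
Steps 1 and 2 show that the following pairings lie in $\mathcal O^{n+5/2}$:
$$\langle f_j,Z_0\rangle=-\tfrac12\Theta^\Lambda_j,\qquad \langle f_j,\nabla W\rangle=q_j\big(\Theta^{mom}_j+\mathcal O^{n+3}\big).$$
Set $H_j=-(\mathsf Rf_j)(t,y_j)$ and $v=\sum\chi_jH_j$. Lemma 3.2a), its $t$ derivatives and interior estimates give $v\in\mathcal O^{n+5/2}_1$. Here we use $|y_j|\lesssim\epsilon^{-1}$ on $\operatorname{supp}\chi_j$. The terms containing $\zeta_a$ have size $\epsilon^{n+1/2-}$ and are supported where $\varrho\sim\epsilon$. Hence
$$(-\Delta-5W_j^4)H_j=-\chi_je+\mathcal O^{n+7/2}_3.$$
Since $u^3(h+v)v\in\mathcal O^{n+9/2}_3$, we obtain $\mathrm{Err}[u+v]=F+\mathcal O^{n+7/2}_3$, where
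$$F=\Big(1-\sum_j\chi_j^2\Big)e+\partial_t^2v-\sum_j[\Delta,\chi_j]H_j\in\mathcal O^{n+5/2}_1.$$
The function $u_{n+1}=u+v-\mathsf GF$ is admissible. By (4.1), its error lies in $\mathcal O^{n+7/2}_3$. ∎

### 4.4 The potential

Admissibility only bounds $u^4-\sum W_j^4$ by $\epsilon^{0-}$. The energy estimate requires us to remove this loss.

**Lemma 4.5.** *Let $n\ge1$ and $u=u_n$. After changing $q$ by $\mathcal O^{5/2}$ and $\xi$ by $\mathcal O^3$, the potential $V_0=5\sum W_j^4$ satisfies*
$$|5u^4-V_0|\lesssim1,\qquad \lambda_j\sim\epsilon,\qquad |\lambda_j'|+|\lambda_j''|+|\xi_j-p_j|+|\xi_j'|+|\xi_j''|\lesssim\epsilon.\tag{4.6}$$
*For $t\ge t_0(n)$, the constants do not depend on $n$.*

*Proof.* The parameter bounds follow from Proposition 4.4. Let $H(t,y_j)=q_j\chi_j(u-W_j)$. Then $|H|\lesssim\epsilon^{2-}\langle y\rangle$, and $H$ is supported in $|y|\lesssim\epsilon^{-1}$. The equation for $u$ gives
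$$LH=-q_j^5\chi_j\partial_t^2W_j+O(\epsilon^{3-}).$$
The first term is $O(\epsilon^2\langle y\rangle^{-1})$, with a constant independent of $n$. On the support, the second is $o(\epsilon^2\langle y\rangle^{-1/2})$. Lemma 3.2b) gives
$$H=\sum_a\alpha_aZ_a+O(\epsilon^2\langle y\rangle^{3/2}),\qquad \alpha_a=\langle H,\zeta_a\rangle\in\mathcal O^2.$$
Replace $q_j$ by $q_j(1-\alpha_0/2)$ and $\xi_j$ by $\xi_j-\lambda_j(\alpha_1,\alpha_2,\alpha_3)$. By (2.1), this absorbs the sum up to $O(\epsilon^{4-})$. On $B(p_j,r_0)$ we then have both $|u-W_j|\lesssim\epsilon^{3/2}\langle y_j\rangle^{3/2}$ and $|u-W_j|\le1$. Since $|W_j|^3\lesssim\epsilon^{-3/2}\langle y_j\rangle^{-3}$, the first bound in (4.6) follows there. Away from these balls, $u$ and $V_0$ tend to 0 uniformly. ∎

## 5 Linear theory

We study
$$Pg-5u^4g=f\tag{5.1}$$
for $u=u_n$. Unless indicated otherwise, constants depend only on $p$, $\sigma$ and the constants in (4.6).

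**Proposition 5.1.** *There is $m_0$, independent of $n$, with the following property. For $m\ge m_0$ and $t_0=t_0(m,n)$ large, (5.1) has a linear solution operator $g=\mathsf Sf$ on $[t_0,\infty)$ with*
$$\|g(t)\|_{H^2}+\|\partial_tg(t)\|_{H^1}\lesssim_{m,n}\epsilon(t)^{m-5}\sup_{s\ge t_0}\epsilon(s)^{-m}\|f(s)\|_{H^1}.$$

### 5.1 Coercivity

For a small constant $r_1\le r_0/4$, define
$$\omega_j=\min\Big(\frac\pi2,\frac{\lambda_j+|x-\xi_j|}{r_1}\Big),\qquad \vartheta_j=\cos\omega_j,\qquad \vartheta_0=\prod_j\sin\omega_j.$$
Then $\sum_{j=0}^N\vartheta_j^2=1$, $\vartheta_0\gtrsim\epsilon$ and $\vartheta_0^2V_0\lesssim_{r_1}1$. Set
$$Q(g)=\int|\nabla g|^2-V_0g^2,\qquad Y_j=\chi_j\lambda_j^{-3/2}Y(y_j),\qquad a_j=\frac\nu{\lambda_j}\langle g,Y_j\rangle,\qquad b_j=\langle g_t,Y_j\rangle.$$
The vector field
$$A=\sum_{j\ge1}\vartheta_j^2\Big(\xi_j'+\frac{\lambda_j'}{\lambda_j}(x-\xi_j)\Big)$$
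follows the motion and contraction of the bubbles. We use the quantities
$$E=\tfrac12\|g_t\|^2+\tfrac12Q(g)+\langle g_t,A\cdot\nabla g\rangle,$$
$$\mathcal X^2=\|g_t\|^2+\|\vartheta_0\nabla g\|^2+\|g\|^2+\sum_{j\ge1}\big(|Q(\vartheta_jg)|+a_j^2\big).$$
By $\vartheta_0\gtrsim\epsilon$ and Hardy's inequality,
$$\epsilon\|(g,g_t)\|_{H^1\times L^2}\lesssim\mathcal X\lesssim\|(g,g_t)\|_{H^1\times L^2}.\tag{5.2}$$

**Lemma 5.2.** *For $r_1$ small and fixed, $|E|\lesssim\mathcal X^2$ and $\mathcal X^2\lesssim E+C(\|g\|^2+|a|^2)$.*

*Proof.* The IMS localisation formula gives
$$Q(g)=\sum_{j=0}^NQ(\vartheta_jg)+O(r_1^{-2}\|g\|^2).$$
Since $\vartheta_0^2V_0$ is bounded, $Q(\vartheta_0g)$ lies between $\frac12\|\vartheta_0\nabla g\|^2-C\|g\|^2$ and $2\|\vartheta_0\nabla g\|^2+C\|g\|^2$.

For $j\ge1$ we have $\|(\vartheta_j-\chi_j)\lambda_j^{-3/2}Y(y_j)\|\lesssim\lambda_j^2$. As $L$ has only one negative eigenvalue,
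$$Q(\vartheta_jg)\ge-2a_j^2-C\|g\|^2.$$
Thus $|Q(\vartheta_jg)|\le Q(\vartheta_jg)+C(a_j^2+\|g\|^2)$. Finally, $|A|\le Cr_1\vartheta_0$ with $C$ independent of $r_1$. The last term of $E$ is therefore absorbed when $r_1$ is small. ∎

### 5.2 Energy estimate

**Lemma 5.3.** *Solutions of (5.1) in $C_t(H^1\times L^2)$ satisfy $|E'|\lesssim\mathcal X^2+\|f\|^2$.*

*Proof.* Put $f_0=f+(5u^4-V_0)g$, so that $\|f_0\|\lesssim\|f\|+\mathcal X$. Integration by parts, justified by density, gives
$$\begin{aligned}E'={}&\langle f_0,g_t+A\cdot\nabla g\rangle+\langle g_t,\partial_tA\cdot\nabla g\rangle-\frac12\int(\operatorname{div}A)g_t^2\\&+\int\Big(\frac12(\operatorname{div}A)(|\nabla g|^2-V_0g^2)-\partial_iA_k\,\partial_ig\,\partial_kg-\frac12(\partial_tV_0+A\cdot\nabla V_0)g^2\Big).\end{aligned}$$
By (4.6), $|\partial_tA|\lesssim\vartheta_0$, so the first line has the required bound.

Let $B=\sum_{j\ge1}\vartheta_j^2\lambda_j'/\lambda_j$. For $j\ge1$ we have $|\nabla\vartheta_j|\lesssim\vartheta_0$, and $1-\vartheta_j^2=\vartheta_0^2$ near $p_j$. Hence
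$$\partial_iA_k=B\delta_{ik}+O(\vartheta_0^2),\qquad \partial_tV_0+A\cdot\nabla V_0=-2BV_0+O(1).$$
The second line therefore equals
$$\frac12\int B(|\nabla g|^2-V_0g^2)+O(\mathcal X^2)=\frac12\sum_{j\ge1}\frac{\lambda_j'}{\lambda_j}Q(\vartheta_jg)+O(\mathcal X^2)=O(\mathcal X^2).\qquad∎$$

### 5.3 Unstable modes

Let $\alpha_j^\pm=a_j\pm b_j$. Both $\partial_tY_j$ and $(\Delta+V_0-\nu^2\lambda_j^{-2})Y_j$ are bounded in $L^2$. It follows that
$$\Big|(\alpha_j^\pm)'\mp\frac\nu{\lambda_j}\alpha_j^\pm\Big|\lesssim\epsilon^{-1}\|g\|+\mathcal X+\|f\|.\tag{5.3}$$

*Proof of Proposition 5.1.* *Step 1: a priori estimate.* On $[t_0,t_1]$, impose
$$\alpha^-(t_0)=0,\qquad (g,g_t)(t_1)=\sum_j\beta_j\Big(\frac{\lambda_j}\nu Y_j,-Y_j\Big)\quad\text{for some }\beta\in\mathbb R^N.\tag{5.4}$$
At $t_1$ we then have $\alpha^+=0$, $\mathcal X\lesssim|\alpha^-|$ and $\|g\|\lesssim\epsilon\mathcal X$.

Write $[\,\cdot\,]$ for the supremum on $[t_0,t_1]$ of $\epsilon^{-m}$ times the absolute value or $L^2$ norm. Take $m$ large and $\epsilon(t_0)\le m^{-2}$. Integrating $g_t$ from $t_1$ gives $[g]\lesssim m^{-1}[\mathcal X]$.

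Integrate (5.3) backwards for $\alpha^+$ and forwards for $\alpha^-$. Since $\nu/\lambda_j\ge4\sigma m$,
$$[\alpha^\pm]\lesssim[g]+\epsilon(t_0)([\mathcal X]+[f])\lesssim m^{-1}([\mathcal X]+[f]).$$
Lemmas 5.2 and 5.3 now yield
$$[\mathcal X]^2\lesssim[g]^2+[\alpha^+]^2+[\alpha^-]^2+m^{-1}([\mathcal X]^2+[f]^2).$$
For large $m$ we conclude that $[\mathcal X]\lesssim[f]$. The same proof works for $t_1=\infty$, with the terminal condition replaced by $[\mathcal X]<\infty$.

*Step 2: existence.* For $f=0$, Step 1 shows that the linear map $\beta\mapsto\alpha^-(t_0)$ is injective. It is thus bijective, and (5.4) can be met for every $f$. Let $t_1\to\infty$ and take a weak limit. By (5.2), we obtain a solution with
$$\alpha^-(t_0)=0,\qquad \|(g,g_t)\|_{H^1\times L^2}\lesssim\epsilon^{m-1}[f].$$
Step 1 with exponent $m-1$ shows that it is unique in this class. Hence it depends linearly on $f$.

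*Step 3: regularity.* Normalise $\|f\|_{H^1}\le\epsilon^m$. Since $\|u^4\|_{W^{1,\infty}}\lesssim\epsilon^{-4}$, we have $\|Pg\|_{H^1}\lesssim\epsilon^{m-5}$. The free propagator grows at most linearly on $H^{k+1}\times H^k$. Thus $g$ equals the Duhamel integral of $Pg$ from $t=\infty$, and that integral gives the stated bound. ∎

## 6 Nonlinear part

*Proof of Theorem 1.4a).* Fix an integer $m\ge\max(m_0,14)$ and take $u=u_{m+3}$. Then $\|\mathrm{Err}[u]\|_{H^1}=o(\epsilon^m)$. Put $\mathcal N[g]=(u+g)^5-u^5-5u^4g$. The function $\phi=u+\mathsf Sf$ solves (1.1) if
$$f=\mathcal N[\mathsf Sf]-\mathrm{Err}[u].\tag{6.1}$$
On the unit ball of $H^2$, the embedding $H^2\subset L^\infty$ gives
$$\|\mathcal N[g]-\mathcal N[\tilde g]\|_{H^1}\lesssim\epsilon^{-3}(\|g\|_{H^2}+\|\tilde g\|_{H^2})\|g-\tilde g\|_{H^2}.$$
Consider the ball $\sup_t\epsilon^{-m}\|f\|_{H^1}\le1$ of continuous $H^1$ valued functions. By Proposition 5.1, the right side of (6.1) has Lipschitz constant $O(\epsilon(t_0)^{m-13})$ there. For large $t_0$ it is a contraction of this ball.

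The resulting solution satisfies $\|\phi-u\|_{H^2}+\|\partial_t(\phi-u)\|_{H^1}\lesssim\epsilon^{m-5}$. Admissibility of $u$ gives
$$\Big\|\phi-\sum_jW_{c_je^{-\sigma t}}(\cdot-\xi_j)\Big\|_{\dot H^1}+\|\partial_t\phi\|\lesssim\epsilon^{1/2-},$$
as well as the bounds on $\xi_j$ and $\|\phi\|_{L^\infty}$. ∎

## 7 Rigidity

Let $\phi$ be a pure multi-bubble at $p$ with comparable scales. All statements in this section concern large times.

### 7.1 Modulation

By the implicit function theorem, we may change $q_j$ by a factor $1+o(1)$ and $\xi_j$ by $o(\lambda_j)$ so that the parameters are $C^1$ and
$$g=\phi-\sum_jW_j,\qquad \int g\,\zeta_a(y_j)\,dx=0\quad\text{for all }a,j.\tag{7.1}$$
Put $\mathfrak d=\|\nabla g\|+\|\phi_t\|$, which tends to 0. Differentiating (7.1) gives $|\lambda_j'|+|\xi_j'|\lesssim\mathfrak d$.

**Lemma 7.1.** *We have $\mathfrak d\lesssim|q|$.*

*Proof.* This is a standard use of energy and hyperbolicity; compare [Jen19, JZZ26]. Define $a_j,b_j,\alpha_j^\pm$ as in Section 5, with no cutoff in $Y_j$ and with $\phi_t$ in place of $g_t$.

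The conserved energy of $\phi$ is $N$ times that of $W$. The energy of $\sum W_j$ differs from this value by $O(|q|^2)$, and $\|(\sum W_j)^5-\sum W_j^5\|_{L^{6/5}}\lesssim|q|^2$. Expanding the energy gives
$$\|\phi_t\|^2+\int\Big(|\nabla g|^2-5\sum_jW_j^4g^2\Big)\le C|q|^2+o(\mathfrak d^2).$$
The quadratic form is uniformly coercive under (7.1) and $a=0$. Otherwise, rescaling a normalised sequence around each bubble would give weak limits $g^j$, orthogonal to $Y$ and all $\zeta_a$, with $\sum\|\nabla g^j\|^2\le1\le\sum\int V(g^j)^2$. This contradicts Lemma 3.1. Therefore
$$\mathfrak d\lesssim M:=\max(|\alpha^+|,|\alpha^-|,|q|),\qquad M\to0.$$
Using the equation and $Y\perp\mathcal Z$, we find
$$\lambda_j(\alpha_j^\pm)'=\pm\nu\alpha_j^\pm+O(M^2),\qquad (\log|q|)'=o(|q|^{-2}).$$
Whenever $|\alpha^\pm|=M$, it follows that $\pm(\log|\alpha^\pm|)'\ge\nu/(2|q|^2)$.

If $|\alpha^+|=M$ at a late time, this equality persists and $M$ increases, which is impossible. If $|\alpha^-|=M$, then $\log(|\alpha^-|/|q|)$ decreases at rate at least 1. Hence eventually $M=|q|$. ∎

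**Lemma 7.2.** *There is $C$ such that, for every small $r>0$ and all sufficiently large $t$,*
$$|q(t')-q(t)|\le Cr^{1/2}|q(t)|\qquad\text{if }|t'-t|\le r.$$
*In particular, $|q|$ varies by a bounded factor on intervals of bounded length, and $|q(t)|\gtrsim e^{-C't}$ for some $C'$.*

*Proof.* Take a smooth radial $\omega$, supported in $1\le|x|\le2$, with $\sqrt3\int\omega/|x|=1$. Put $\omega_r=r^{-2}\omega((x-\xi_j(t))/r)$. The centre moves by $o(r)$ on the interval. Newton's theorem, Lemma 7.1 and $\|\omega_r\|_{L^{6/5}}\lesssim r^{1/2}$ give
$$\langle\phi(t'),\omega_r\rangle=q_j(t')+O(r^{1/2}|q(t')|).$$
The derivative of the left side in $t'$ is $O(r^{-1/2}|q(t')|)$. This proves the estimate with $\sup_{|t'-t|\le r}|q|$ on the right. For small $r$, that supremum is then at most $2|q(t)|$. ∎

### 7.2 The scale law

Let $\mathfrak e(t_0)=\sup_{t\ge t_0-1}\max_j|\xi_j(t)-p_j|$.

**Proposition 7.3.** *For every $\eta\in C_c^\infty(-1,1)$,*
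$$\Big|\int\eta(t-t_0)\,\mathsf Kq(t)\,dt\Big|\lesssim_\eta|q(t_0)|\big(|q(t_0)|^{1/24}+\mathfrak e(t_0)^{1/2}\big).$$

*Proof.* Translate time so that $t_0=0$. In this proof, $\epsilon$ is the number $|q(0)|^2$, and
$$\mathfrak R=\epsilon^{1/2}(\epsilon^{1/48}+\mathfrak e^{1/2}),\qquad D=3+\max d_{jk}.$$
Fix $j$, and put $r=|x-p_j|$ and $g_j=\phi-W_j$. For $t\in[-2,D]$, Lemmas 7.1 and 7.2 give
$$\lambda_k\sim\epsilon,\qquad \|\tilde\chi_jg_j\|_{\dot H^1}+\|\phi_t\|+|\lambda_k'|+|\xi_k'|\lesssim\epsilon^{1/2}.$$

*Step 1: the remainder leaves the core.* We claim that
$$\int_{-1}^1\int\chi_jW_j^4g_j^2\,dx\,dt\lesssim\epsilon^{7/6},\qquad \int_{-1}^1\Big|\int\chi_j\phi_t\,\partial_t(\partial_qW_j)\,dx\Big|dt\lesssim\epsilon^{1/2+1/48}.\tag{7.2}$$
Set $T=\epsilon^{-1/6}$. Cover $[-1,1]$ by consecutive intervals $[t_1,t_1+T\lambda_j(t_1)]$. On one of them, freeze $\bar q=q_j(t_1)$ and $\bar\xi=\xi_j(t_1)$, and define
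$$w(\tau,y)=\bar q\,\big[\chi_j\big(\phi-W_{\bar q}(\cdot-\bar\xi)\big)\big](t_1+\bar q^2\tau,\bar\xi+\bar q^2y).$$
Let $\tilde g$ be the same rescaling of $\chi_jg_j$. In these variables, the parameters of $W_j$ move by $O(T\epsilon^{1/2})$. Taylor expansion in the parameters gives
$$w=Z(\tau)+\tilde g+O_{\dot H^1}(T^2\epsilon),\qquad Z(\tau)\in\mathcal Z,\qquad \|\nabla\tilde g\|+\|w_\tau\|\lesssim\epsilon^{1/2}.\tag{7.3}$$

We apply stability around $W$ and finite speed of propagation on each unit $\tau$ interval. They bound the rescaled difference $\phi-W_{\bar q}(\cdot-\bar\xi)$ by $CT\epsilon^{1/2}$ in $L^5L^{10}$ over $\operatorname{supp}\chi_j$. The commutator with the cutoff is $O(\epsilon^{3/2})$ in $L^2_y$. Therefore
$$\|w_{\tau\tau}+Lw\|_{L^1([0,T];L^2)}\lesssim T^3\epsilon=\epsilon^{1/2}.$$
By (7.1), $|\langle\tilde g,\zeta_a\rangle|\lesssim T\epsilon$. Also,
$$\|\mathsf v\tilde g\|\lesssim\inf_Z\|\mathsf v(\tilde g-Z)\|+\sum_a|\langle\tilde g,\zeta_a\rangle|.$$
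Lemma 3.3 and (7.3) now give
$$\frac1T\int_0^T\|\mathsf v\Pi_0w_\tau\|^2+\|\mathsf v\tilde g\|^2\,d\tau\lesssim\frac\epsilon T+T^4\epsilon^2\lesssim\epsilon^{7/6}.\tag{7.4}$$
Summing over the intervals proves the first bound in (7.2). The region where $0<\chi_j<1$ contributes only $O(\epsilon^3)$.

For the second bound, (2.1) gives $\partial_t(\partial_qW_j)=\lambda_j^{-2}\Xi(y_j)$, where
$$\Xi=2\lambda_j'(1+y\cdot\nabla)\Lambda W+2\xi_j'\cdot\nabla\Lambda W,\qquad |\Xi|\lesssim\epsilon^{1/2}\langle y\rangle^{-2}.$$
By parity and $\langle\nabla\Lambda W,\nabla W\rangle=0$, we have $\Pi_0\Xi=\Xi$. Freeze the parameters in $y_j$ and split the pairing at $|y|=R$. The spatial integral in question is then bounded by a constant times
$$\epsilon^{-1/2}|\langle\Pi_0w_\tau,\Xi\rangle|+T\epsilon\lesssim R^{3/2}\|\mathsf v\Pi_0w_\tau\|+R^{-1/2}\epsilon^{1/2}+T\epsilon.$$
Taking $R=\epsilon^{-1/24}$ and using (7.4) proves the claim.

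*Step 2: the scaling content.* Since $(\Delta+5W_j^4)\partial_qW_j=0$, equation (1.1) gives
$$\frac d{dt}\int\chi_j\phi_t\,\partial_qW_j-\int g_j[\Delta,\chi_j]\partial_qW_j=\int\chi_j\phi_t\,\partial_t(\partial_qW_j)+\int\chi_j(\phi^5-W_j^5-5W_j^4g_j)\partial_qW_j.$$
As $|\partial_qW_j|\lesssim\epsilon^{-1/2}|W_j|$, the last integral is $O(\epsilon^{-1/2}\int\chi_jW_j^4g_j^2+\epsilon^2)$. By (7.2), the right side is $O(\mathfrak R)$ in $L^1(-1,1)$.

On the left, replace $\partial_qW_j$ by $\sqrt3/r$. The difference is $O((\epsilon+\mathfrak e)^{1/2})$ in $L^2$, and $O(\epsilon+\mathfrak e)$ in $C^1$ on $\operatorname{supp}\nabla\chi_j$. We may also replace $g_j$ by $\phi$, because
$$\int r^{-1}[\Delta,\chi_j]r^{-1}=\int\operatorname{div}(r^{-2}\nabla\chi_j)=0.$$
Multiplying by $\eta$ and integrating by parts in time, we obtain
$$\iint\phi\,\big(\eta''\chi_jr^{-1}-\eta[\Delta,\chi_j]r^{-1}\big)\,dx\,dt=O(\mathfrak R).\tag{7.5}$$

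*Step 3: absence of radiation.* The function
$$\Psi(t,x)=\frac{\eta(t)\chi_j(x)-\eta(t-r)}r$$
is Lipschitz and belongs to $C^\infty_tH^2_x$. The bracket in (7.5) equals $P\Psi$, and
$$\Psi(t,p_j)=\eta'(t),\qquad \Psi(t,p_k)=-\frac{\eta(t-d_{jk})}{d_{jk}}\quad(k\ne j).$$
Apply Green's formula on $\{t\le s\}$. For large $s$, the boundary term is supported in $|r-s|\le1$. After one integration by parts in $r$, it is bounded by the $L^2$ norms of $\phi_t$, $\nabla\phi$ and $\phi/r$ on this shell. These tend to 0. Hence
$$\lim_{s\to\infty}\iint_{t\le s}\phi^5\Psi=O(\mathfrak R).\tag{7.6}$$

For $t\ge D$, the support of $\Psi$ lies in the domain of dependence of $\{t=D,\ r\ge D-1\}$. The data there extend to data of energy norm $O(\epsilon^{1/2})$. Small data theory bounds $\phi^5$ by $C\epsilon^{5/2}$ in $L^1L^2$ on this domain. Since $\Psi\in L^\infty L^2$, this part of (7.6) is $O(\epsilon^{5/2})$.

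For $t\le D$, the support of $\Psi$ is bounded. On it, $\phi^5-\sum W_k^5$ is $O(\epsilon)$ in $L^1_x$, because $\|W_k^4\|_{L^{6/5}}\lesssim\epsilon^{1/2}$. By (2.1),
$$\int\phi^5\Psi\,dx=4\pi\sqrt3\sum_kq_k(t)\Psi(t,p_k)+O(\mathfrak R).$$
The time integral of the sum is $-\int\eta\,(\mathsf Kq)_j\,dt$. Thus (7.6) proves the proposition. ∎

### 7.3 Asymptotics

*Proof of Theorem 1.4b).* Let $\tilde q$ be the convolution of $q$ with a nonnegative mollifier supported in $(-r,r)$, with $r$ small. By Lemma 7.2,
$$|\tilde q-q|\le Cr^{1/2}|q|,\qquad \iota_j\tilde q_j\sim|q|.$$
Apply Proposition 7.3 to the mollifier and its derivatives. For all $m\ge0$,
$$|\partial_t^m\tilde q|\lesssim_{m,r}|q|,\qquad |\partial_t^m\mathsf K\tilde q|\lesssim_{m,r}|q|\big(|q|^{1/24}+\mathfrak e^{1/2}\big).\tag{7.7}$$

*Step 1: exponential decay.* The pair $(p,\iota)$ is not balanced and $\Gamma(0)$ is symmetric. Separate $\ker\Gamma(0)$ from the open orthant with signs $\iota$ by a hyperplane. This gives $\ell\in\mathbb R^N$ such that $\iota_k(\Gamma(0)\ell)_k\le0$ for all $k$, with at least one strict inequality. Define
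$$\mathcal F(t)=\sum_j\ell_j\Big(\tilde q_j(t)+\sum_{k\ne j}\frac1{d_{jk}}\int_t^{t+d_{jk}}\tilde q_k\Big).$$
Then $|\mathcal F|\lesssim|q|$. By (7.7) and comparability, there is $\kappa>0$ with
$$\mathcal F'=\ell\cdot\mathsf K\tilde q+(\Gamma(0)\ell)\cdot\tilde q\le-\kappa|q|.$$
Hence $\int_t^\infty|q|\lesssim|q(t)|$, so this integral decays exponentially. By Lemma 7.2 and $|\xi_j'|\lesssim|q|$, so do $|q|$ and $\mathfrak e$.

*Step 2: the leading term.* Let
$$\sigma=\sup\{b:\ e^{bt}|q(t)|\text{ is bounded}\}.$$
By Step 1 and Lemma 7.2, $0<\sigma<\infty$. Cut off $\tilde q$ at early times and put $f=\mathsf K\tilde q$. By (7.7), $f$ and its derivatives are $O(e^{-(\sigma+2\gamma)t})$ for some $\gamma\in(0,\sigma)$. Decrease $\gamma$ so that $\det\Gamma$ has no zero in $|\operatorname{Re}z-\sigma|\le\gamma$, except possibly $\sigma$.

With $\hat f(z)=\int e^{zt}f\,dt$, Laplace inversion gives
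$$\tilde q(t)=-\frac1{2\pi i}\int_{\operatorname{Re}z=\sigma-\gamma}e^{-zt}\Gamma(z)^{-1}\hat f(z)\,dz.$$
Move the contour to $\operatorname{Re}z=\sigma+\gamma$. By Lemma 3.4a),
$$\tilde q(t)=c^{(r)}e^{-\sigma t}+O(e^{-(\sigma+\gamma)t}),\qquad c^{(r)}\in\ker\Gamma(\sigma).$$
The definition of $\sigma$ forces $c^{(r)}\ne0$, so $|q|\sim e^{-\sigma t}$.

Finally, $\limsup_{t\to\infty}|e^{\sigma t}q-c^{(r)}|\lesssim r^{1/2}$, uniformly in small $r$. Letting $r\to0$ shows that $e^{\sigma t}q$ converges to a nonzero $c\in\ker\Gamma(\sigma)$. Comparability gives $\iota_jc_j>0$ for every $j$. ∎
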